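\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sO}{\mathcal O}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\NE}{\overline{\mathrm{NE}}}

\title[Finitely generated automorphism groups]{Finite generation of automorphism groups of threefolds over the algebraic closure of a finite field}
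\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oguiso proved that a smooth projective surface birational to a K3 surface over $\overline{\F}_p$, $p$ odd, has finitely generated automorphism group, and that this fails over every larger algebraically closed field. We show that, for every prime $p$, the group of components of the automorphism group of every smooth projective variety of dimension at most three over $\overline{\F}_p$ is finitely presented, and even of type $F_\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be any prime number and let $k_0$ be an algebraic closure of $\F_p$. For a projective variety $X$ over a field $k$, we write $\Aut(X/k)$ for its automorphism group and $\Aut^0(X/k)$ for the identity component. We write $N_\Z$ for the lattice of numerical classes of divisors, and $\Aut^*(X)$ for the image of the automorphism group in ${\rm GL}(N_\Z)$. A group is \emph{of type $F_\infty$} if it has a classifying space with finitely many cells in each dimension. Such a group is finitely presented.

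The purpose of this paper is to prove the following theorem and its corollary.

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety over $k_0$ with $\dim X\le 3$.
\begin{enumerate}
\item For every field extension $k_0\subset k$, the group $\Aut(X_k/k)/\Aut^0(X_k/k)$ is of type $F_\infty$. In particular, it is finitely generated.
\item For every algebraic subgroup $\mathbf L\subset{\rm GL}(N_\Z\otimes\Q)$, the group $\Aut^*(X)\cap\mathbf L$ is of type $F_\infty$.
\end{enumerate}
\end{theorem}

Oguiso \cite[Theorems 1.1 (1) and 2.4 (3)]{Og20} proved finite generation for non-rational surfaces with $p$ odd. Theorem \ref{main} removes both restrictions, strengthens the conclusion, and covers all threefolds.

\begin{corollary}\label{cor}
Let $k$ be an algebraically closed field of odd characteristic and let $d\in\{2,3\}$. A smooth projective variety of dimension $d$ over $k$ with discrete, non-finitely generated automorphism group exists if and only if $k$ is transcendental over its prime field.
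\end{corollary}

\begin{remark}
\begin{enumerate}
\item We use neither the minimal model program nor abundance for threefolds. This is why no condition on $p$ or on the Kodaira dimension appears.
\item We do not know whether Theorem \ref{main} holds in dimension at least four. Our proof uses the fact that a threefold has only curves and divisors as proper subvarieties of positive dimension.
\end{enumerate}
\end{remark}

The question of finite generation goes back to Mazur \cite{Ma93}. Lesieutre \cite{Le18} found the first counterexample, in dimension six, and Dinh and Oguiso \cite{DO19} found complex ones in every dimension $d\ge2$. Oguiso \cite{Og20} carried their construction over to odd characteristic. Rational examples are given in \cite{DOY22} for $d\ge 3$ and in \cite{DOYZ26} for complex surfaces. None of these constructions works over $k_0$. Positive results in characteristic $p$ include the cone conjecture for K3 surfaces with $p$ odd \cite{LM18} and for Enriques surfaces \cite{Wa19, BMS26}.

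Our proof has an arithmetic part and a geometric part. The arithmetic part is the following statement. It is a finite field form of Matsusaka's boundedness theorem (compare \cite{Ko85}), and we give a direct proof.

\begin{theorem}\label{orbits}
Let $X$ be a smooth projective threefold over $k_0$. The ample classes $A\in N_\Z$ with a given Hilbert polynomial and with $A-K_X$ ample form finitely many $\Aut^*(X)$-orbits.
\end{theorem}

The geometric part supplies enough ample classes of bounded degree. We move a fixed class by integral points $\gamma$ of the Zariski closure of $\Aut^*(X)$, and Theorem \ref{uniform} gives a criterion, uniform in $\gamma$, for the result to be ample. To verify the criterion we combine the Hodge index theorem with weights of Lie algebras, a method which comes from Dinh--Sibony \cite{DS04}, Cantat--Zeghib \cite{CZ12} and Lo Bianco \cite{LB19}. It turns out that, up to virtually polycyclic groups, $\Aut^*(X)$ is either arithmetic or a geometrically finite group of isometries of a hyperbolic space.

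Theorem \ref{orbits} is proved in Section \ref{s2}. Sections \ref{s3}--\ref{s5} contain the geometric part. Theorem \ref{main} and Corollary \ref{cor} are proved in Sections \ref{s6} and \ref{s7}.

In Sections \ref{s2}--\ref{s6}, $X$ is a smooth projective threefold over $k_0$, $K$ is its canonical class and $H$ is an ample class. We put $N=N_\Z\otimes\R$. The product $xy$ of $x,y\in N$ is an element of the space $N^*$ of curve classes. The letter $Z$ always denotes a prime divisor, and $C$ an irreducible curve.

\section{Proof of Theorem \ref{orbits}}\label{s2}

We use the following two results.

\begin{theorem}[{\cite[II.6.2]{Ko96}}]\label{kollar}
Let $L$ be an ample divisor with $H^1(X,-L)\ne0$. Suppose that $X$ is covered by a family of curves $D$ with $((p-1)L-K)D>0$. Then some curve $C$ satisfies $LC\le 6\,LD/\big(((p-1)L-K)D\big)$.
\end{theorem}

\begin{theorem}[Diskant's inequality, \cite{BFJ09, Cu15}]\label{diskant}
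Let $\alpha,\beta$ be nef and big classes on a projective threefold, and put $s_i=\alpha^i\beta^{3-i}$. Then $\alpha-r\beta$ is pseudo-effective for
$$r=s_0^{-1/2}\Big(s_2^{1/2}-\big(s_2^{3/2}-s_0^{1/2}s_3\big)^{1/3}\Big).$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{orbits}]
Put $d=A^3$. All constants depend only on the Hilbert polynomial.

Apply Theorem \ref{kollar} to $L=mA-K$. Its bound is at most $12$ for $m\ge3$, whereas $LC\ge m-1$. Hence, for $m\ge14$, we have $H^2(X,mA)=0$ and
$$h^0(mA)\ge\chi(mA)=dm^3/6+O(m^2).$$
Let $X_m$ be the image of the map defined by $|mA|$. If $\dim X_m\le2$, then $\deg X_m\le dm^2$ and $h^0(mA)\le dm^2+2$. So $\dim X_{m_1}=3$ for a constant $m_1$.

We claim that $\deg X_m\ge dm^3-O(m^2)$ when $m_1$ divides $m$. Choose sections $s_0,\dots,s_3$ of $m_1A$ with $s_1/s_0,s_2/s_0,s_3/s_0$ algebraically independent. Extend the lexicographic monomial valuation in these functions to a valuation $\nu$ of $k_0(X)$, and identify its value group with $\Z^3$. The set $S_m=\nu(H^0(mA)\setminus0)$ has $h^0(mA)$ elements. It lies in $m\Delta$, where the Newton--Okounkov body $\Delta$ has volume $d/6$ \cite{KK12}.

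The convex body $m_1\Delta$ has bounded volume and contains the lattice simplex with vertices $\nu(s_i)$. After an integral affine change of coordinates, this simplex belongs to a finite list and $m_1\Delta$ lies in a fixed ball. Let $P$ be the convex hull of $S_m$, and let $i$ be the index of the lattice generated by the differences of elements of $S_m$. This lattice contains the edges of the simplex, so
$$h^0(mA)\le\vol(P)/i+O(m^2).$$
The Hilbert function of $X_m$ in degree $j$ is at least the number of $j$-fold sums of elements of $S_m$. Hence $\deg X_m\ge6\vol(P)/i$ \cite{KK12}, and the claim follows. In particular, $X\dashrightarrow X_m$ is birational for large $m$.

Fix such an $m$, and a finite field over which $X$ and divisors generating $N_\Z$ are defined. The variety $X_m$ is defined over this field. Its degree and the dimension of its ambient space are bounded. So there are only finitely many possibilities for $X_m$.

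Suppose that two classes give the same $X_m$. On a normal model $Y$ dominating $X_m$ and the two copies of $X$, we obtain nef classes $A_1,A_2,M$ with
$$A_i^3=d,\qquad M^3\ge d-O(1/m),\qquad A_i-M\ \text{effective}.$$
By Theorem \ref{diskant}, $M-rA_2$ is pseudo-effective, where $r\to1$ as $m\to\infty$. Hence $A_1^2A_2\le d/r<d+1$ if $m$ was chosen large enough. This number is an integer, and it is at least $d$ by the Khovanskii--Teissier inequality. So it equals $d$.

Theorem \ref{diskant} now shows that $A_1-A_2$ is pseudo-effective. By symmetry, $A_1\equiv A_2$. Thus the two morphisms $Y\to X$ contract the same curves. They differ by an automorphism of $X$, which identifies the two given classes.
\end{proof}

\section{Intersection numbers on threefolds}\label{s3}

In this section we prove five lemmas which do not involve automorphisms.

For $D\in N$ put $Q_D(x,y)=Dxy$. If $D$ is a non-zero nef class or a prime divisor, then $Q=Q_D$ has exactly one positive eigenvalue by the Hodge index theorem. It is non-degenerate if $D$ is ample. We call $x$ \emph{forward} for $Q$ if $Q(x,x)\ge0$ and $Q(x,H)\ge0$. Nef classes are forward, and two forward classes pair non-negatively. We shall often use the following facts.
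\begin{itemize}
\item[(H1)] If $Q(x,x)\ge0$, $x\notin\ker Q$ and $Q(x,y)=0$, then $Q(y,y)\le0$. Equality implies $y\in\R x+\ker Q$, and even $y\in\ker Q$ if $Q(x,x)>0$.
\item[(H2)] If $x^2=xy=y^2=0$, then $x$ and $y$ are proportional.
\item[(H3)] If $xZ=0$, then $xC=0$ for every curve $C\subset Z$.
\end{itemize}

We also recall some properties of the volume which hold in every characteristic \cite{BFJ09, Cu15}. The function $\vol$ is continuous. On the big cone, $\vol^{1/3}$ is concave and $\vol$ is of class $C^1$, with differential $3\langle B^2\rangle\in N^*$ at $B$. Consider the birational morphisms $\mu:Y\to X$ from normal projective varieties, and the ample $\Q$-divisors $A$ on $Y$ with $\mu^*B-A$ big. Then $\langle B^2\rangle$ is a limit of classes $\mu_*(A^2)$, and
$$\vol(B)=\sup A^3,\qquad \langle B^2\rangle L=\sup A^2\mu^*L\quad(L\text{ nef}).$$
For nef classes we have Siu's inequality $\vol(A_1-A_2)\ge A_1^3-3A_1^2A_2$.

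A $\Q$-divisor is \emph{mobile} if some multiple moves without fixed components. A pseudo-effective class has a divisorial Zariski decomposition $B=P+N_\sigma(B)$. Here $P$ is a limit of mobile classes, $N_\sigma(B)$ is an effective $\R$-divisor, and $\vol(P)=\vol(B)$ \cite{Na04, CHMS14}.

For a class $B$ and a curve $C$ put
$$m(B,C)=\frac{\max(0,-BC)}{|KC|+2}.$$
The proof of the first lemma follows the idea of Schwede's $F$-adjunction \cite{Sc09}.

\begin{lemma}\label{mult}
If $|M|$ is non-empty and has no fixed component, then every member has multiplicity at least $m(M,C)$ along $C$.
\end{lemma}

\begin{proof}
We may assume $MC<0$. Let $\mathfrak m$ be the maximal ideal of $\sO_{X,C}$, let $\mathfrak b\subset\mathfrak m$ be the base ideal, and let $\mu$ be its order. Since there is no fixed component, $\mathfrak m^s\subset\mathfrak b$ for some $s$.

Put $q=p^e$. Choose $r$ maximal with $\mathfrak b^r\not\subset\mathfrak m^{[q]}$, and then $j$ maximal with $\mathfrak m^j\mathfrak b^r\not\subset\mathfrak m^{[q]}$. We have $(r+1)\mu\ge q$ and $j<s$. Fix a divisor $A$ such that $I_C(A)$ is globally generated. There is a section $\sigma$ of $rM+jA$ with $\sigma\notin\mathfrak m^{[q]}$ and $\mathfrak m\sigma\subset\mathfrak m^{[q]}$.

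Multiplication by $\sigma$, followed by the trace of Frobenius, gives a map
$${\rm Fr}^e_*\mathcal L\to\sO_X,\qquad \mathcal L=\sO_X((1-q)K-rM-jA).$$
By Fedder's lemma, the trace sends an ideal into $\mathfrak m$ exactly when the ideal lies in $\mathfrak m^{[q]}$. So our map induces a non-zero map ${\rm Fr}^e_*(\mathcal L|_C)\to\sO_C$.

Multiplying $\mathcal L|_C$ by the conductor gives a line bundle $\mathcal L'$ on the normalization $\tilde C$, with a non-zero map ${\rm Fr}^e_*\mathcal L'\to\sO_{\tilde C}$. By duality, $\omega_{\tilde C}^{1-q}\otimes\mathcal L'^{-1}$ has a section. Hence
$$(1-q)KC-rMC\le2(q-1)+O(1).$$
Dividing by $q$ and letting $e\to\infty$, we get $-MC/\mu\le KC+2$.
\end{proof}

\begin{lemma}\label{loss}
Let $B$ be big and $L$ nef. Suppose that $BLZ\ge0$ for every component $Z$ of $N_\sigma(B)$. Then every curve $C$ not contained in the support of $N_\sigma(B)$ satisfies
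$$\langle B^2\rangle L\le B^2L-m(B,C)^2\,LC.$$
\end{lemma}

\begin{proof}
First let $B$ be mobile and let $j$ be sufficiently divisible. Let $M_j$ be the free part of $|jB|$ on a birational model. Two general members of $|jB|$ meet in the image of $M_j^2$ plus an effective cycle on the base locus. By Lemma \ref{mult}, that cycle contains $C$ with multiplicity at least $j^2m(B,C)^2$. The inequality follows, since $\langle B^2\rangle L=\sup_j M_j^2L/j^2$. By continuity it holds for big limits of mobile classes.

In general write $B=P+N_\sigma(B)$. We have $\vol(B+x)\ge\vol(P+x)$ with equality at $x=0$, so $\langle B^2\rangle=\langle P^2\rangle$. Moreover, $PC\le BC$ and $B^2L-P^2L=(B+P)LN_\sigma(B)\ge0$.
\end{proof}

\begin{lemma}\label{nef}
If $\xi^2=0$ and $\xi HZ\ge0$ for every $Z$, then $\xi$ is nef.
\end{lemma}

\begin{proof}
Assume $\xi\neq 0$. Let $A$ be very ample on a birational model of $X$. The Hodge index theorem on a general member of $|A|$ gives $\xi A^2\ge0$. So $\langle B^2\rangle\xi\ge0$ for every big $B$. Hence $\vol(H+t\xi)$ is non-decreasing for $t\ge0$, and $\xi$ is pseudo-effective.

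Write $\xi=P+N_\sigma(\xi)$. From $\xi^2H=0$ we get $\xi HP=0$, and $\xi HZ=0$ for every component $Z$ of $N_\sigma(\xi)$. Since $P^2H\ge0$, (H1) shows that $P\in\R\xi$ and $\xi Z=0$. If $N_\sigma(\xi)\ne0$, then $\xi$ is a positive multiple of $N_\sigma(\xi)$, and it is nef by (H3). Otherwise $\xi$ is a limit of mobile classes. Then Lemma \ref{mult} gives $0=\xi^2H\ge m(\xi,C)^2HC$ for every $C$.
\end{proof}

\begin{lemma}\label{adj}
Let $L$ be nef.
\begin{enumerate}
\item Suppose that $L^2Z>0$, and that $LC\ge\delta>0$ whenever $LC>0$. Then $(K+Z)ZL\ge-3L^2Z/\delta$.
\item If $L^2Z=0$ and $(K+Z)ZL<0$, then $LZ$ is proportional to a rational class.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from a resolution of $Z$ and contract $(-1)$-curves of $L$-degree zero as long as possible. On the resulting smooth surface $T$ we have $K_TL\le(K+Z)ZL$, since the conductor is effective.

Let $\varepsilon>0$. By the cone theorem, we can write $L=\beta+\sum a_iC_i$ on $T$. Here $\beta$ is pseudo-effective with $K_T\beta\ge-\varepsilon$, the $a_i$ are positive, and the $C_i$ are extremal curves with $-3\le K_TC_i<0$. Thus
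$$-K_TL\le3\sum a_i+\varepsilon,\qquad L^2Z\ge\sum a_iLC_i.$$
If $LC_i=0$, then $C_i^2\ge0$, so $L$ is proportional to $C_i$ and $L^2Z=0$. Both assertions follow.
\end{proof}

\begin{lemma}\label{kernel}
Let $D$ be nef with $D^2\ne0$. There are only finitely many prime divisors $E_j$ with $DE_j=0$, and $Q_H$ is negative definite on their span. Every $x\in\ker Q_D$ can be written as $u+e$, where $e$ is in this span and $uE_j=0$ for all $j$. If $u\ne0$, then $D^3=0$ and $u^2$ is a negative multiple of $D^2$.
\end{lemma}

\begin{proof}
The form $Q_H$ is negative definite on $\ker Q_D$, because $HD^2>0$. Distinct prime divisors pair non-negatively under $Q_H$, so the $E_j$ are linearly independent.

Choose $e$ so that $u=x-e$ satisfies $uHE_j=0$ for all $j$. Then $u^2Z\le0$ for every $Z$ by (H1): use $H$ if $Z$ is some $E_j$, and use $D$ otherwise. So $-u^2$ is non-negative on big classes and vanishes on $D$.

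If $D$ is big, this gives $u^2=0$. If $D^3=0$ and $D^2y>0$, then $D+\varepsilon y$ is big for small $\varepsilon>0$ by Siu's inequality. In this case we get $-u^2\in\R_{\ge0}D^2$. In both cases $u^2E_j=0$, whence $uE_j=0$ by (H1). Finally, $u^2=0$ implies $u=0$.
\end{proof}

\section{A uniform criterion for ampleness}\label{s4}

The goal of this section is Corollary \ref{cosets}.

Let ${\rm O}\subset{\rm GL}(N_\Z)$ be the group preserving $K$ and the Riemann--Roch polynomial $\chi$, hence also the cubic form. Choose a norm on $N$ such that the ball $\sB_5$ consists of ample classes, where
$$\sB_r=\{x\in N\mid\|x-H\|\le r\}.$$
We give $N^*$ the dual norm. Fix a subspace $V\subset N$ and put $R=\NE(X)\cap V^\perp$.

\begin{definition}\label{adm}
Let $b\ge0$, and let $\Omega\subset N$ be a compact set such that $xv^2>0$ for all $x\in\sB_5$ and $v\in\Omega$. An element $\gamma\in{\rm O}$ is \emph{$(\Omega,b)$-admissible} if $\gamma V=V$, $\gamma R=R$, and some $v\in\Omega$ has the following properties.
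\begin{enumerate}
\item[(i)] $\gamma(v+y)$ is nef for all $y\in V$ with $\|y\|\le1$.
\item[(ii)] $\gamma(x+bv)\cdot\gamma v\cdot Z\ge0$ for all $x\in\sB_5$ and all $Z$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{uniform}
Given $\Omega$ and $b$, there is a constant $c_0$ such that $\gamma(\sB_1+c_0v)$ consists of nef classes for all $\gamma$ and $v$ as in Definition \ref{adm}.
\end{theorem}

\begin{proof}
Transport $H$, $v$, the balls and the norm by $\gamma$, and keep the same letters. The balls need no longer be ample, but their elements are positive on $R\setminus0$. The lattice, the cubic form, $K$ and $V$ are unchanged. In particular, $Q_H$ is still non-degenerate with one positive eigenvalue. The constants in the notation $\lesssim$ and $O(\cdot)$ are independent of $\gamma$ and $v$. Put
$$\rho(B)=\vol(B)-B^3.$$

\emph{Step 1. After enlarging $b$, we have $0\le\rho(B)\lesssim1$ for all $B=x+tv$ with $x\in\sB_5$ and $t\ge b$.}

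Enlarge $b$, independently of $\gamma$, so that $B^2v>0$ for these $B$. By (ii) and Lemma \ref{loss}, $\rho(x+tv)$ is non-increasing in $t$ where $x+tv$ is big. The same is clear where it is not big. By (i) we have $\NE(X)\cap v^\perp\subset R$, so $x+tv$ is ample for large $t$. Hence $\rho(B)\ge0$, and it remains to bound $\vol(B)$ for $t=b$.

Let $A$ be ample on a birational model, with $B-A$ big. By (ii), $ABv\le B^2v$. The classes $A,B,v$ are forward for $Q_v$ on this model. The Hodge index theorem for $Q_v$ and for $Q_A$ gives
$$(A^2v)(Bv^2)\le2(ABv)(Av^2),\qquad (A^3)(Av^2)\le(A^2v)^2.$$
As $A^2v\le ABv$, we obtain $A^3\le2(B^2v)^2/(Bv^2)\lesssim1$. This proves Step 1.

\smallskip
Let $c\ge0$ be the least number such that $\sB_1+cv$ is nef. We assume that $c$ is large and derive a contradiction. The class $L=H+cv$ is ample, and
\begin{equation}\label{norm}
\|\theta\|\le L\theta\qquad\text{for all }\theta\in\NE(X).
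\end{equation}
By Step 1, every class in $\sB_5+cv$ is big.

\emph{Step 2. If $B\in\sB_3+cv$, then every component $Z$ of $N_\sigma(B)$ satisfies $VZ=0$.}

Put $d=LvZ$, so that $\|vZ\|\le d$. For $x\in\sB_4$ we have
$$2x+cv-\tfrac13L=\tfrac53\big(x'+\tfrac25cv\big)\qquad\text{with }x'\in\sB_5.$$
By (ii), it follows that
$$(x+cv)^2Z=x^2Z+c(2x+cv)vZ\ge cd/3-O(\|Z\|).$$
Integrating along the segment from $B$ to $B'=B+Z/\|Z\|$ gives $B'^3-B^3\ge cd/\|Z\|-O(1)$.

The function $\vol(B+tZ)^{1/3}$ is concave and non-decreasing, and it is constant for small $t\le0$. Hence $\vol(B')=\vol(B)$, and Step 1 yields
\begin{equation}\label{cd}
cd\lesssim\|Z\|.
\end{equation}
In particular, $\|LZ\|\lesssim\|Z\|$ and $L^2Z=HLZ+cd\lesssim\|Z\|$. By \eqref{norm}, all curves satisfy $LC\gtrsim1$. So Lemma \ref{adj} (1) gives $-Z^2L\lesssim\|Z\|$.

Since $Hv^2\gtrsim1$, the signature of $Q_H$ gives $\|Z\|^2\lesssim-Z^2H+O(d^2)$. Since $L^2v\gtrsim c$, the Hodge index theorem for $Q_v$ gives $cZ^2v\lesssim d^2$. Therefore
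$$\|Z\|^2\lesssim-Z^2L+O(d^2)\lesssim\|Z\|+\|Z\|^2/c^2.$$
Thus $\|Z\|\lesssim1$, which means that $\gamma^{-1}Z$ lies in a fixed finite set of classes.

Suppose $VZ\ne0$. Then $\|yZ\|\gtrsim1$ for some $y\in V$ with $\|y\|\le1$. Applying \eqref{norm} to $(v\pm y)Z$ gives $d\ge\|yZ\|\gtrsim1$. This contradicts \eqref{cd} for large $c$, and proves Step 2.

\emph{Step 3. Conclusion.}

By the minimality of $c$, some curve $C$ is negative on an element of $\sB_2+cv$. Then $LC\le2\|C\|$, and $B_0C\le-\|C\|$ for some $B_0\in\sB_3+cv$. We have $C\notin R$. By (H3), $C$ lies in no divisor $Z$ with $VZ=0$.

For $0\le t\le1/4$, the class $B_t=B_0+tL$ is a positive multiple of an element of $\sB_3+cv$. It satisfies $B_tC\le-\|C\|/2$, so $m(B_t,C)\gtrsim1$. If $VZ=0$, then $LZ\in R$ and hence $B_tLZ\ge0$. By Step 2, Lemma \ref{loss} applies and gives
$$-\frac{d}{dt}\rho(B_t)\ge3\,m(B_t,C)^2LC\gtrsim\|C\|.$$
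Step 1 now shows that $\|C\|\lesssim1$. So $\gamma^{-1}C$ lies in a fixed finite set of classes outside $V^\perp$. By (i), $vC\ge\|C|_V\|\gtrsim1$. For large $c$ this contradicts $LC\le2\|C\|$.
\end{proof}

\begin{corollary}\label{cosets}
The $(\Omega,b)$-admissible elements lie in finitely many cosets $\Aut^*(X)\gamma$.
\end{corollary}

\begin{proof}
Choose $r>3\|K\|$ so that every ball of radius $r/3$ meets $N_\Z$. Take $A\in N_\Z$ within distance $r/3$ of $r(H+c_0v)$. Then $A$ belongs to a fixed finite set, and both $\gamma A$ and $\gamma A-K$ are ample.

By Theorem \ref{orbits}, the classes $\gamma A$ form finitely many $\Aut^*(X)$-orbits. The stabilizer of $A$ in ${\rm O}$ is finite, because $Q_A$ is negative definite on the orthogonal complement of $A$.
\end{proof}

\section{Classes of square zero}\label{s5}

The main result of this section is Proposition \ref{rigid}. We work in the following setting.

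Let $\mathbf G\subset{\rm GL}(N)$ be a non-trivial connected perfect algebraic group defined over $\Q$. Let $\sG$ be the identity component of the Lie group $\mathbf G(\R)$, and $\mathfrak g$ its Lie algebra. Put
$$\Gamma=\sG\cap{\rm GL}(N_\Z),\qquad G=\Gamma\cap\Aut^*(X).$$
We assume that $G$ is Zariski dense in $\mathbf G$. Then $\sG$ preserves $K$ and $\chi$, so $\Gamma\subset{\rm O}$. A vector with finite $G$-orbit is fixed by $\sG$. Since $\mathbf G$ is perfect, it has no non-trivial character and its radical is unipotent.

By Kronecker's theorem, some $g\in G$ has spectral radius greater than $1$. Replacing $g$ by $g^{-1}$ if necessary, we assume that its spectral radius is at least that of $g^{-1}$. Let $\exp(a')$, with $a'\in\mathfrak g$, be the hyperbolic part of $g$.

If $x,y$ lie in the top eigenspace of $a'$, then $xy=0$, since its weight is too large to occur in $N^*$. By (H2), this eigenspace is a line. By the Perron--Frobenius theorem, it is spanned by a nef class $\xi_+$.

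Choose a Levi subalgebra containing $a'$, a maximal split Cartan subspace containing $a'$, and positive roots which are non-negative on $a'$. Then $\xi_+$ is a highest weight vector of non-zero weight. A positive root not orthogonal to this weight gives a subalgebra $\mathfrak{sl}_2(\R)\subset\mathfrak g$. It has elements $a,n$ with $[a,n]=n$, such that $n\xi_+=0$ and $\xi_+$ has positive $a$-weight. From now on, weights are eigenvalues of $a$.

If $x$ has the top weight, then $x^2=x\xi_+=0$. So $\xi_+$ spans the top weight space. The bottom weight space is spanned by an element $\xi_-$ of ${\rm SL}_2(\R)\xi_+$. Put
$$\sF=\sG\xi_+,\qquad V={\rm span}\,\sF,\qquad R=\NE(X)\cap V^\perp.$$
Every $\xi\in\sF$ satisfies $\xi^2=0$, and $\xi H^2>0$ by connectedness.

Let $\sC$ be the closed convex cone generated by $G\xi_+$. It consists of nef classes and spans $V$. By the interior of $\sC$ we mean its interior in $V$.

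\begin{definition}
A prime divisor $Z$ is \emph{vertical} if $Q_Z$ vanishes on $V\times V$, and \emph{horizontal} otherwise. We denote by $\sE$ the set of prime divisors with $VZ=0$. A pair in $\sF\times\sF$ is \emph{opposite} if, up to positive factors, it lies in the $\sG$-orbit of $(\xi_+,\xi_-)$.
\end{definition}

If $D$ is in the interior of $\sC$, then $DZ=0$ exactly when $Z\in\sE$. So $\sE$ is finite by Lemma \ref{kernel}.

\begin{lemma}\label{pairs}
Opposite pairs are dense in $\sF\times\sF$. There is an opposite pair $(\xi_0,\eta_0)$ of nef classes such that $\xi_0Z\ne0$ for all $Z\notin\sE$.
\end{lemma}

\begin{proof}
Write $\mathfrak g=\mathfrak g_{<0}\oplus\mathfrak g_{\ge0}$ according to the weights. The first summand kills $\xi_-$, and the second preserves the line $[\xi_+]$. So the orbit of $[\xi_+]$ under the unipotent group $\exp\mathfrak g_{<0}$ is Zariski open in $\P\sF$. Here we use that the real points of an orbit of a unipotent group form a single real orbit. Therefore the classes opposite to any given class contain a non-empty Zariski open subset of $\P\sF$. Such a subset is dense and meets $G[\xi_+]$.

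Let $\Lambda$ be the closure of $G[\xi_+]$ in the locally compact space $\P\sF$. Its points are represented by nef classes. By Zariski density, $G\xi_+$ contains a basis of $V$ whose elements are all attracted to $[\xi_+]$ by the powers of $g$. Hence every non-empty open subset of $\Lambda$ spans $V$. By Baire's theorem, some $[\xi_0]\in\Lambda$ avoids the countably many proper subspaces $V\cap\ker Q_Z$ with $Z\notin\sE$. Finally choose $\eta_0\in G\xi_+$ opposite to $\xi_0$.
\end{proof}

\begin{lemma}\label{sign}
We have $\xi\eta Z\ge0$ for all $\xi,\eta\in\sF$ and all $Z$.
\end{lemma}

\begin{proof}
Suppose that $\xi\eta Z<0$. We may assume that $(\xi,\eta)$ is opposite. Then $[\xi]$ and $[\eta]$ lie on a translate of the circle ${\rm SL}_2(\R)[\xi_+]$. Any two distinct points of this circle are opposite.

The function $\zeta\mapsto\zeta HZ$ has different signs at $\xi$ and $\eta$. So it vanishes at two distinct points $\xi',\eta'$ of the circle, and $\xi'Z=\eta'Z=0$ by (H1). Choose $\gamma\in\sG$ sending $(\xi',\eta')$ to $(\xi_0,\eta_0)$ up to positive factors.

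Apply Lemma \ref{kernel} to $D=\xi_0+\eta_0$, and write $\gamma Z=u+e$. We have $Ve=0$ and $V\cdot\gamma Z\ne0$. So $u\ne0$, $u\xi_0=u\eta_0=0$, and $u^2$ is a negative multiple of $\xi_0\eta_0$.

Now move $(\xi_0,\eta_0)$ to $(\xi,\eta)$. We obtain a class $u'$ with $u'\xi=u'\eta=0$ and $u'^2Z>0$. Then $Q_Z$ is positive definite on the plane spanned by $u'$ and $\xi-\eta$. This contradicts the Hodge index theorem.
\end{proof}

\begin{proposition}\label{rigid}
If there are only finitely many vertical prime divisors, then they all belong to $\sE$, and every class in $\sF$ is nef.
\end{proposition}

\begin{proof}
Let $Z$ be vertical. Its class is fixed by $\sG$. By (H1), the space $VZ$ has dimension at most one, so $\sG$ acts trivially on it. Since $\xi_+Z$ has positive weight, it is zero. Hence $VZ=0$.

Let $Z$ be horizontal and let $v$ be in the interior of $\sC$. Then $v^2Z>0$, and $\xi vZ\ge0$ for all $\xi\in\sF$ by Lemma \ref{sign}. So $\xi$ is forward for $Q_Z$. Lemma \ref{nef} now shows that $\xi$ is nef.
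\end{proof}

\section{Proof of Theorem \ref{main} (2) for threefolds}\label{s6}

Type $F_\infty$ is preserved by extensions and by passage to subgroups or overgroups of finite index. Polycyclic groups have this property, and so do arithmetic groups \cite{BS73}.

Take the identity component of the Zariski closure of $\Aut^*(X)\cap\mathbf L$, and let $\mathbf G$ be the last term of its derived series. Then $\Aut^*(X)\cap\mathbf G$ is Zariski dense in $\mathbf G$. The quotient of $\Aut^*(X)\cap\mathbf L$ by this subgroup is virtually a solvable subgroup of an arithmetic group, hence virtually polycyclic.

So we may assume that $\mathbf G$ is non-trivial. We are then in the setting of Section \ref{s5}, and it suffices to show that $G$ is of type $F_\infty$.

\subsection{The cubic form does not vanish on $V$}

\begin{proposition}\label{big}
In this case $G$ has finite index in $\Gamma$.
\end{proposition}

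\begin{proof}
Take $v$ in the interior of $\sC$. Then $v^3>0$, so $v=A+D$ with $A$ ample and $D$ an effective $\R$-divisor. Every vertical divisor is a component of $D$. By Proposition \ref{rigid}, $\sF$ is nef and $\sE$ is the set of vertical divisors. After rescaling $v$, condition (i) of Definition \ref{adm} holds for every $\gamma\in\Gamma$.

We show next that $\sG$ fixes $R$ pointwise. A class in $\NE(X)$ is a sum of classes from the cones $\NE(Z)$ with $Z\subset D$, and of a class in $\NE(X)$ on which $D$ is non-negative. On a horizontal $Z$ the class $v$ is nef and big, so the $v$-trivial part of $\NE(Z)$ is spanned by the finitely many $v$-trivial curves of $Z$. Hence $R$ lies in the span of the curves contained in members of $\sE$ and of the remaining $V$-trivial curves. The latter are finite in number, so their classes are fixed.

Let $Z\in\sE$, and let $D_0$ be the part of $D$ supported on $\sE$. For nef $x$, the equality $vxZ=0$ gives $AxZ\le-D_0xZ$. The classes $D_0$ and $Z$ are fixed, so the $G$-orbit of $xZ$ is bounded. If $x$ is integral, the orbit is finite. Thus $(\gamma x-x)Z=0$ for all $x\in N$ and $\gamma\in\sG$. By (H3), the classes of curves in $Z$ are fixed as well.

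It remains to prove (ii). It is trivial for $Z\in\sE$, so let $Z$ be horizontal. We claim that $(K+Z)Z\xi\ge0$ for all $\xi\in\sF$. Otherwise, by Lemma \ref{adj} (2) and Baire's theorem, $\xi Z$ lies on a fixed line for all $\xi$ in a non-empty open subset of $\sF$. Then $VZ$ is a line, so $Q_Z$ has rank at most one on $V$. As $V$ is spanned by isotropic vectors, $Z$ is vertical. This proves the claim.

For $\gamma\in\Gamma$ put $z=\gamma^{-1}Z$. The claim gives $(K+z)zv\ge0$. By Lemma \ref{kernel}, $Q_v$ is non-degenerate on $N/{\rm span}\,\sE$. With the quotient norm on this space, we get
$$\|z\|^2\lesssim 2(v^2z)^2/v^3-z^2v\lesssim(v^2z)^2+\|z\|,$$
where the constants are independent of $\gamma$ and $Z$. So $\|z\|\lesssim1+v^2z$. The image of $N_\Z$ in the quotient is discrete, and $v^2z>0$. It follows that $\|z\|\lesssim v^2z$. This is (ii) for a suitable $b$.

Thus every element of $\Gamma$ is $(\{v\},b)$-admissible, and Corollary \ref{cosets} applies.
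\end{proof}

Hence $G$ is arithmetic in this case, and so it is of type $F_\infty$.

\subsection{The cubic form vanishes on $V$}

By (H1), the space $\xi V$ is at most a line for every $\xi\in\sF$. By (H2), $\xi\eta\ne0$ for non-proportional $\xi,\eta\in\sF$. So all these lines coincide, and
$$xy=q(x,y)F\qquad(x,y\in V),$$
where $F\ne0$ is the square of a nef class. The form $q$ is a positive multiple of $Q_H|_V$, so it has signature $(1,\dim V-1)$. Both $F$ and $q$ are $\sG$-invariant. We have $FZ\ge0$, with equality exactly when $Z$ is vertical.

Let $\mathbb H\subset V$ be the forward sheet of the hyperboloid $q(x,x)=1$. The group $\exp\mathfrak g_{<0}$ acts by translations on $\partial\mathbb H\setminus\{[\xi_-]\}$, and its orbit of $\xi_+$ spans $V$. So it induces all translations. The same holds with $\xi_+$ and $\xi_-$ exchanged. Hence $\sG\to{\rm SO}(V)^0$ is surjective.

A non-trivial action of $\mathfrak{sl}_2(\R)$ on $(V,q)$ has top weight $1$. Thus $\xi_\pm$ have weights $\pm1$, and all other weights of $N$ lie in $\{0,\pm\frac12\}$.

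\begin{lemma}\label{rankone}
No non-zero nilpotent element of $\mathfrak g$ commutes with $a$.
\end{lemma}

\begin{proof}
Let $y$ be such an element. It kills $\xi_\pm$. Let $j\ge1$ be maximal with $y^j\ne0$, and choose a weight vector $x$ with $\zeta=y^jx\ne0$. Then $\binom{2j}{j}\zeta^2=y^{2j}(x^2)=0$, and $\zeta\xi_+\xi_-=0$.

By (H1) for $Q_{\xi_+}$, we have $\zeta\xi_+\in\R F$. If this product vanishes, then $\zeta\in\R\xi_+$ by (H2). Otherwise $\zeta$ has weight $-1$. In both cases $x$ is a multiple of $\xi_+$ or $\xi_-$. So $yx=0$, a contradiction.
\end{proof}

Consequently, the Levi subalgebra is the sum of $\mathfrak{so}(V)$ and a compact algebra, and the unipotent radical has no part of weight zero. Every hyperbolic element of $\sG$ is conjugate to some $\exp(ta)$, and $a'$ is a positive multiple of $a$. By \cite{BH62}, the image $\bar\Gamma$ of $\Gamma$ in ${\rm SO}(V)$ is a lattice. The kernel of $\Gamma\to\bar\Gamma$ is finitely generated and virtually nilpotent.

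For the next lemma we need a result of Benoist \cite[Proposition 1.1]{Be00}: an irreducible linear group preserving a properly convex open cone contains an element with a unique, simple eigenvalue of maximal modulus. The reduction to the irreducible case is similar to one in \cite{CZ12}.

\begin{lemma}\label{face}
The element $a$ acts trivially on ${\rm span}\,R$, and $\sG R=R$.
\end{lemma}

\begin{proof}
Suppose that $a$ acts non-trivially. Consider the subquotients of ${\rm span}\,R$, and their duals, on which $a\ne0$ and $G$ preserves a closed salient convex cone with non-empty interior. Let $W$ be one of minimal dimension. Since $R\subset V^\perp$, its weights lie in $\{0,\pm\frac12\}$.

The cone contains a Perron--Frobenius eigenvector of $g$, which has positive weight. By minimality, this vector generates $W$. So $a\ne0$ on every non-zero quotient of $W$. By duality, $a\ne0$ on every non-zero submodule.

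Let $W_1$ be a non-zero proper submodule. If it contains a non-zero vector of the cone, then the span of its intersection with the cone contradicts minimality. If it does not, then $W/W_1$ contradicts minimality. So $W$ is irreducible.

By Benoist's result, the weights $\pm\frac12$ are simple on $W$. Their weight spaces span a submodule, since the unipotent radical acts trivially on $W$ and the Levi subalgebra has integral weights. Thus $\dim W=2$. But then the two edges of the cone are invariant, a contradiction.

So $a$ acts trivially on ${\rm span}\,R$, and so does every element of $\mathfrak g$ of non-zero weight. By Lemma \ref{rankone}, $\sG$ acts on this space through a compact group. The Zariski dense subgroup $G$ has dense image in that group. Hence $\sG R=R$.
\end{proof}

\begin{lemma}\label{square}
If $Z$ is horizontal and $w\in\sC$, then $Z^2w\ge0$.
\end{lemma}

\begin{proof}
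By $G$-invariance and linearity, we may assume $w=\xi_+$. The weight $-1$ component of $Z$ is a limit of positive multiples of $g^{-2j}Z$. So it is a non-negative multiple of $\xi_-$. Since $\exp(tn)\xi_-\in\sF$ for all $t$, it follows that $n^2Z=\ell\xi_+$ with $\ell\ge0$.

Choose $u\in V$ of weight zero with $nu=\xi_+$. The invariance of the cubic form under $n$ gives
$$Q_Z(nZ,\xi_+)=0,\qquad Q_Z(nZ,u)=-\tfrac12Z^2\xi_+,\qquad Q_Z(nZ,nZ)=-\tfrac12\ell\,Z^2\xi_+.$$
Also $Q_Z(u,\xi_+)=0$. By (H1), $Q_Z$ is negative semidefinite on the span of $u$ and $nZ$. The Cauchy--Schwarz inequality reads
$$(Z^2\xi_+)^2\le2\ell\,|Q_Z(u,u)|\,Z^2\xi_+ .$$
Hence $Z^2\xi_+\ge0$.
\end{proof}

When Proposition \ref{rigid} does not apply, we obtain a fibration instead.

\begin{lemma}\label{fib}
Suppose that there are infinitely many vertical prime divisors. Let $U\subset N$ be the smallest subspace defined over $\Q$ which contains $V$.
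\begin{enumerate}
\item There are a birational morphism $\mu:X'\to X$ from a normal projective threefold, and a fibration $\pi:X'\to S$ onto a smooth projective surface, such that $\mu^*U\subset\pi^*N^1(S)_\R$. After rescaling, $F$ is the image of the class of a fiber, and $q$ extends to $U$ as the intersection form of $S$.
\item There is a $\Gamma$-invariant locally finite arrangement of hyperplanes in the open forward cone of $(U,q)$ such that the nef classes in this cone form a union of closed chambers.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The rational functions whose polar divisor has $F$-degree zero form a proper subfield of $k_0(X)$, which is algebraically closed in $k_0(X)$. It is stable under the automorphisms inducing elements of $G$. It is larger than $k_0$, since ${\rm Pic}(X)\otimes\Q$ has finite dimension when the base field is $k_0$.

Let $S$ be a smooth projective model of this subfield. By flattening and normalizing, we may assume that $\pi:X'\to S$ is equidimensional. Its fibers are connected. If $M$ is the pull-back of a very ample divisor on $S$, then $F\cdot\mu_*M=0$.

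Suppose that $S$ is a curve. Then $\mu_*M$ is a fixed class, so $\xi_+\cdot\mu_*M\in R$ has weight $1$. It vanishes by Lemma \ref{face}. Then all divisorial components of the images of the fibers belong to $\sE$, which is absurd. So $S$ is a surface.

Let $v$ be the pull-back to $X'$ of a class in the interior of $\sC$. Since $Mv^2=0$, (H1) for $Q_v$ gives $M^2v\le0$. So $v$ has degree zero on the fibers. Let $D\subset S$ be an irreducible curve. By the Hodge index theorem, on each component of $\pi^{-1}(D)$ the class $v$ is numerically the pull-back of a class of some degree on $D$. This degree $c_D$ is the same for all components, as the fibers are connected.

Let $A$ be ample on $X'$, of degree $e$ on the fibers. The class $\bar v=\pi_*(vA)/e$ satisfies $\bar vD=c_D$ for every $D$. Hence $v=\pi^*\bar v$. This proves (1), since being a pull-back is a linear condition defined over $\Q$.

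(2) The space $U$ is $\sG$-stable, and we regard it as a subspace of $N^1(S)_\R$. The linear form $x\mapsto K_Sx$ on $U$ does not change when $S$ is blown up. So it is $G$-invariant. It therefore kills $\xi_+$, then $V$, and then $U$. Thus $K_S$ lies in the negative definite space $U^\perp$.

Write the class of an irreducible curve $D\subset S$ as $u_D+y$, with $u_D\in U$ and $y\in U^\perp$. By adjunction,
$$q(u_D,u_D)\ge-2-y^2-K_Sy\ge-2+K_S^2/4.$$
All the $u_D$ lie in one rational multiple of the dual lattice of $U\cap N_\Z$. Take the hyperplanes $u^\perp$ for all vectors $u$ of this lattice with $-2+K_S^2/4\le q(u,u)<0$. They form a locally finite $\Gamma$-invariant arrangement, and the nef classes are cut out by some of them.

Finally, let $v$ be in the interior of $\sC$. If $q(u_D,v)=0$, then the rational class $u_D$ is orthogonal to $V$, hence zero. So the nef classes have non-empty interior in $U$, and (2) follows.
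\end{proof}

\begin{proposition}\label{core}
Let $\Omega_0\subset\mathbb H$ be compact. The elements $\gamma\in\Gamma$ with $\gamma\Omega_0\cap\sC\ne\emptyset$ lie in finitely many cosets $G\gamma$.
\end{proposition}

\begin{proof}
By Corollary \ref{cosets} and Lemma \ref{face}, it suffices to find $\Omega$ and $b$ such that (i) and (ii) hold for all these $\gamma$. Choose $w_0\in\gamma\Omega_0\cap\sC$. Constants below are independent of $\gamma$ and $Z$.

In every case we shall choose $v$ so that $w=\gamma v$ is nef, $w^2\in\R_{>0}F$ and $wV\subset\R F$. This has two consequences. First, (ii) holds for vertical $Z$, because $wZ\in R$. Second, $\gamma x$ is forward for $Q_w$ for every ample $x$. Indeed, for $\gamma'\in\sG$ the class $\gamma'^{-1}w$ has positive square for $Q_x$. So $(\gamma'x)^2w=x^2\cdot\gamma'^{-1}w$ never vanishes, and $\sG$ is connected.

From now on $Z$ is horizontal, and $\alpha=FZ>0$.

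\emph{Case 1. There are finitely many vertical divisors.}
By Proposition \ref{rigid}, the whole forward cone of $V$ is nef. Take $\Omega=r\Omega_0$ and $w=rw_0$ with $r$ large. Then (i) holds. By Lemma \ref{square}, $Z$ is forward for $Q_w$. So (ii) holds with $b=0$.

\smallskip
In the other two cases we use Lemma \ref{fib}, so that $\alpha\ge1$. Only finitely many closed chambers meet $\Omega_0$. In the interior of each, choose an integral class $v$ such that $v+y$ stays in the chamber for all $y\in V$ with $\|y\|\le1$. Let $\Omega$ be the finite set of these classes. For each of our $\gamma$, some $v\in\Omega$ satisfies (i).

\emph{Case 2. There are infinitely many vertical divisors, and $KF\ge0$.}
Put $y=Z+K/2$. By Lemma \ref{adj} (1) with $\delta=1$,
$$y^2w\ge K^2v/4-3q(v,v)\alpha\ge-O(\alpha),\qquad yw^2\ge q(v,v)\alpha.$$
So $y+sw$ is forward for $Q_w$, for a constant $s$. Pairing it with $\gamma x$, where $x\in\sB_5$, gives $\gamma x\cdot wZ\ge-O(1)$. Since $w^2Z\ge q(v,v)$, this proves (ii).

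\emph{Case 3. There are infinitely many vertical divisors, and $KF<0$.}
The $\mu$-exceptional divisors have degree zero against $\mu^*w^2$, so they do not dominate $S$. Hence the dualizing sheaf of the generic fiber of $\pi$ has degree $KF<0$. By Riemann--Roch, every line bundle of degree zero on this fiber is trivial. So the hyperplane $F^\perp\subset N$ is spanned by vertical divisors.

For $x\in F^\perp$, the class $x\xi_+$ therefore lies in ${\rm span}\,R$. It has weight zero by Lemma \ref{face}, so it is a multiple of $\xi_-\xi_+$. Thus $xV\subset\R F$ for all $x\in F^\perp$. If $D$ is in the interior of $\sC$, it follows that $F^\perp=\R D\oplus\ker Q_D$. Writing $\sE=\{E_j\}$, we obtain from Lemma \ref{kernel}
$$F^\perp=V'\oplus{\rm span}\,\sE,\qquad V'=\{x\in F^\perp\mid xE_j=0\text{ for all }j\}\supset U.$$
Moreover, $xy=q(x,y)F$ on $V'$, for a non-degenerate extension of $q$ with one positive eigenvalue.

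Choose $h\in N$ with $hF=1$. After adding elements of ${\rm span}\,\sE$ and of $V'$, we may assume that $hHE_j=0$ for all $j$ and $h^2V'=0$. Then $h^2E_j\le0$ by (H1). Write
$$Z=\alpha h+u+\sum e_jE_j,\qquad u\in V'.$$
The matrix $(HE_iE_j)$ is negative definite with non-negative off-diagonal entries, and $HE_iZ\ge0$. Hence $e_j\le0$ for all $j$, and $h^2Z\ge\alpha h^3$.

The class $h-u/\alpha$ is $Q_Z$-orthogonal to $V'$. So (H1) gives $h^2Z\le q(u,u)/\alpha$. Together with Lemma \ref{square}, this yields
$$q(u,u)\ge\alpha^2h^3,\qquad 2\alpha\,q(u,w_0)=Z^2w_0\ge0.$$
Write $u=sw_0+u'$ and $w=tw_0+w'$, with $u'$ and $w'$ orthogonal to $w_0$. Let $|\cdot|$ be the norm defined by $-q$ on $w_0^\perp$. Then $s\ge0$, $|u'|\le s+O(\alpha)$ and $|w'|\le t=O(1)$. Therefore
$$q(u,w)\ge st-|u'||w'|\ge-O(\alpha).$$
So $Z^2w\ge-O(\alpha^2)$, and $Z+s'\alpha w$ is forward for $Q_w$, for a constant $s'$. Pairing it with $\gamma x$ gives $\gamma x\cdot wZ\ge-O(\alpha)$, which is (ii).
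\end{proof}

We can now finish the proof. Let $\bar G$ be the image of $G$ in the lattice $\bar\Gamma$. It preserves the non-empty convex set $\sC\cap\mathbb H$.

Choose a $\bar\Gamma$-invariant family of disjoint open horoballs, possibly empty, whose complement is compact modulo $\bar\Gamma$. Choose an open ball whose $\bar\Gamma$-translates cover that complement. The balls and horoballs give a cover of $\sC\cap\mathbb H$ by relatively open convex sets, so its nerve is contractible.

By Proposition \ref{core}, the balls meeting $\sC$ form finitely many $\bar G$-orbits. Each ball meets only finitely many members of the cover, and no two horoballs meet. As the nerve is connected, $\bar G$ has finitely many orbits of simplices on it. The stabilizers are finitely generated and virtually abelian. By Brown's criterion \cite{Bro87}, $\bar G$ is of type $F_\infty$.

The kernel of $G\to\bar G$ is finitely generated and virtually nilpotent. Hence $G$ is of type $F_\infty$, and Theorem \ref{main} (2) is proved for threefolds. \qed

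\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{s7}

Theorem \ref{main} (2) is trivial for curves. Let $S$ be a smooth projective surface over $k_0$, and put $X=S\times\P^1$. An automorphism of $X$ preserving the subspace $N^1(S)_\R$ permutes the fibers of $X\to S$, so it descends to $S$. Hence $\Aut^*(S)$ is the subgroup of $\Aut^*(X)$ which preserves this subspace and the class of $S\times\{0\}$. These are algebraic conditions. So Theorem \ref{main} (2) for $S$ follows from the case of threefolds.

For any smooth projective $X$, the homomorphism
$$\Aut(X/k_0)/\Aut^0(X/k_0)\to\Aut^*(X)$$
has finite kernel \cite[Theorem 2.10]{Br19}. This gives Theorem \ref{main} (1) for $k=k_0$. The components of the automorphism group scheme are geometrically connected and have $k_0$-points. So the group of components does not change under an extension $k_0\subset k$, and Theorem \ref{main} follows. \qed

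In Corollary \ref{cor}, the ``only if'' part is Theorem \ref{main} (1), and the ``if'' part is \cite[Corollary 1.2]{Og20}. \qed

\end{document}
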